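\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\hh}{\mathsf h}

\begin{document}
\title{On the moduli of Fano threefolds and of intermediate Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $g$-dimensional intermediate Jacobians of rationally connected threefolds are shown to depend on exactly $g(g+1)/2$ moduli if $g\leq 6$, on $2g+13$ if $7\leq g\leq 10$ and on $3g+3$ if $g\geq 10$. Thus a general principally polarized abelian variety is such an intermediate Jacobian if and only if its dimension is at most $6$. The main step is a sharp bound for the moduli of a Fano threefold with arbitrary terminal singularities. The same bound disproves Khashin's description of the birational maps of the Fano threefold of degree $10$.
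\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth projective rationally connected threefold over $\CC$. It has no holomorphic $3$-form, so its intermediate Jacobian
\begin{equation}
J(X):=H^{1,2}(X)/H^3(X,\ZZ)
\end{equation}
is a principally polarized abelian variety, of dimension $g=h^{1,2}(X)$. A family of such threefolds has a period map with values in the moduli space $\mathcal A_g$.

\begin{defi}\it $m(g)$ is the largest dimension of the image in $\mathcal A_g$ of such a period map.\end{defi}

The first question of Schottky type for these threefolds is the following.

\begin{prob} Compute $m(g)$. For which $g$ is a general point of $\mathcal A_g$ the intermediate Jacobian of a rationally connected threefold?\end{prob}

Blowing up curves produces all Jacobians. Conic bundles produce Prym varieties, which are dense in $\mathcal A_g$ for $g\leq 5$, see \cite{Be}. Kanev \cite{Kan} related pencils of Del Pezzo surfaces to Prym--Tyurin varieties of covers of $\PP^1$. Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO} then proved that the covers with group $W(E_6)$ dominate $\mathcal A_6$. The obstacle to an upper bound is that the minimal model program of $X$ may end with a singular Fano threefold. These are bounded \cite{Ka1}, which gives a negative answer when $g$ exceeds an unspecified constant, but they are not classified. Here the problem is solved for every $g$.

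\begin{thm}\label{main} One has
$$
m(g)=\begin{cases} g(g+1)/2 & \text{if } g\leq 6,\\ 2g+13 & \text{if } 7\leq g\leq 10,\\ 3g+3 & \text{if } g\geq 10.\end{cases}
$$
For $g\leq 6$ a general point of $\mathcal A_g$ is the intermediate Jacobian of a rationally connected threefold. For $g\geq 7$ a very general polarized abelian variety of dimension $g$ is not even isogenous to one.
\end{thm}

The paper has three themes. The first two prove this theorem, and the third applies the first to an old question of birational geometry.
\medskip\par\noindent
(1) {\it The moduli of Fano threefolds with terminal singularities.}
\medskip\par\noindent
(2) {\it Covers of the line with group $W(E_8)$ and Del Pezzo fibrations of degree one.}
\medskip\par\noindent
(3) {\it The birational involutions of the Fano threefold of degree $10$.}
\medskip

(1) For a variety $V$ let $t(V)$ be the least transcendence degree over $\QQ$ of a subfield of $\CC$ over which $V$ can be defined. For a Fano threefold $Y$ with terminal singularities, not necessarily $\QQ$-factorial, let $\rho(Y)$ be the rank of $\Cl Y$ and let $2g(Y)$ be the dimension of the weight three part of $H^3(Y,\QQ)$.

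\begin{thm}\label{fano} If $\Aut Y$ is finite then $t(Y)\leq g(Y)+17-\rho(Y)$.\end{thm}

Equality holds for a very general sextic double solid, where $t=68$ and $g=52$. The closest earlier result is the formula of Brown and Fatighenti \cite[Theorem 1]{BF} for $h^1(T_Y)-h^0(T_Y)$, which assumes that $Y$ has quotient singularities and that $|-K_Y|$ contains a K3 surface. For the deformation theory of $Y$ see Namikawa \cite{Na} and Sano \cite{Sa}. As in \cite{BF} we compare $\Omega^2$ with $\Omega^2(-K_Y)$. Since $|-K_Y|$ can be empty and the singularities can have moduli, we do this on a resolution, and we estimate the local terms by the monodromy of Du Val sections.

(2) Let $\LL$ be a local system of $\QQ$-vector spaces with finite monodromy on a Zariski open set $j:B^0\hookrightarrow\PP^1$. Its {\it Prym--Tyurin variety} $P(\LL)$ is defined up to isogeny by
\begin{equation}
H^1(P(\LL),\QQ)=H^1(\PP^1,j_*\LL).
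\end{equation}

\begin{thm}\label{E8} For every $g\geq1$ there is a family of local systems $\LL$, with monodromy in $W(E_8)$, such that $P(\LL)$ has dimension $g$ and depends on $\min\{g(g+1)/2,\,2g+13\}$ moduli. Each $P(\LL)$ is isogenous to the intermediate Jacobian of a smooth threefold fibred over $\PP^1$ in Del Pezzo surfaces of degree one.\end{thm}

The moduli are counted by the degeneration used in \cite{ADFIO} for $E_6$, in which the branch points collide in pairs. Our roots are chosen so that the resulting matrix is triangular.

(3) Let $X$ be a smooth prime Fano threefold of degree $10$. In the 1980s Khashin constructed elementary birational maps from $X$ to threefolds of the same family, centred at points, lines, conics, twisted cubics and elliptic quartics. He stated without proof that every birational map from $X$ to a Fano threefold of index one is a composition of maps of these five types. Our source is the introduction of \cite{DIM}, where the structure of $\Bir X$ is recorded as an open problem. A general point $p\in X$ lies on a net of elliptic quartics. Inverting each of them with respect to the origin $p$ defines an involution $\iota_p\in\Bir X$.

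\begin{thm}\label{khashin} Let $X$ be very general and let $p$ run over the very general points of $X$. There is a homomorphism from $\Bir X$ onto the free product $\ast_p\,\ZZ/2$ which sends $\iota_p$ to the generator of index $p$, and which is trivial on all compositions of isomorphisms and Sarkisov links of the five types above. In particular Khashin's statement is false.\end{thm}

Elliptic involutions are familiar from \cite{CPR}. The passage from links which occur in no relation to free products is due to Blanc, Lamy and Zimmermann \cite{BLZ}, see also Zikas \cite{Zi}. Here the absence of relations follows from theorem \ref{fano}.
\medskip\par
\underline{Further notations} $q(F)$ irregularity of a desingularization of a surface $F$. $e(\cdot)$ topological Euler number. $\varepsilon$ a small positive rational number.

\section{The weight three part of a Mori fibre space}
We compute in the Grothendieck group of polarizable rational Hodge structures of weight three. An abelian variety $A$ has the class $[A]:=[H^1(A,\QQ)(-1)]$, which determines $A$ up to isogeny. For any variety $V$ put
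\begin{equation}
\hh(V):=\sum_i(-1)^{i+1}\bigl[\mathrm{Gr}^W_3H^i_c(V,\QQ)\bigr].
\end{equation}
This is additive on locally closed decompositions and it vanishes if $\dim V\leq 1$. So for an irreducible surface $F$ it is the class of the Albanese variety of a desingularization, which is a Jacobian if $F$ is uniruled. For a smooth projective rationally connected threefold $\hh(X)=[J(X)]$.

We recall that $t(A\times B)\leq t(A)+t(B)$, and that $t(A)\leq g(g+1)/2$ if $\dim A=g$. By Chow's theorem, $t(B)\leq t(A)$ whenever $B$ is an isogeny factor of a power of $A$.

Let $\LL$ be as in the introduction, with stalk $\mathsf L$ and monodromy group $G$, and let $\gamma_1,\dots,\gamma_b$ be its non trivial local monodromies. Computing the Euler characteristic of $j_*\LL$ gives
\begin{equation}\label{dimP}
2\dim P(\LL)=\sum_{i=1}^b\operatorname{codim}\mathsf L^{\gamma_i}-2\operatorname{codim}\mathsf L^G.
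\end{equation}

\begin{prop}\label{dP} Let $f:Y\to\PP^1$ be a projective threefold whose general fibre is a smooth Del Pezzo surface, and let $\LL$ be the local system of the orthogonal complements of the canonical class. Then
$$\hh(Y)=[P(\LL)]+\sum\hh(F),$$
where $F$ runs over the components of the special fibres. Moreover $t(P(\LL))\leq 2\dim P(\LL)+13$.\end{prop}
\begin{proof} Let $B^0$ be the set of smooth Del Pezzo fibres. In the Leray spectral sequence over $B^0$, weight three occurs only in $H^1_c(B^0,R^2f_*\QQ)$, and the graded piece is $H^1(\PP^1,j_*\LL)(-1)$. This gives the formula. Since $\LL$ has rank at most $8$, \eqref{dimP} gives $b\leq 2\dim P(\LL)+16$. Finally $P(\LL)$ is an isogeny factor of a power of $J(C)$, where $C\to\PP^1$ is the $G$-cover which trivializes $\LL$, and $C$ is defined over an algebraic extension of the field of cross ratios of the $b$ branch points.\end{proof}

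\begin{prop}\label{conic} Let $f:Y\to S$ be a threefold Mori fibre space over a rational surface. Then $\hh(Y)=[A]$ for an abelian variety with $t(A)\leq 3\dim A$.\end{prop}
\begin{proof} Choose curves $\Delta_i\subset S$ such that $f$ is smooth over their complement $S^0$. The surface $S$ has rational singularities, so its cohomology has no part of odd weight. Hence $\hh(f^{-1}S^0)=-\sum[J(\Delta_i)]$, where Jacobians are those of the normalizations. The fibres of $f$ are curves, and all but finitely many are conics. The surface $f^{-1}\Delta_i$ is irreducible, and it is birationally ruled over $\Delta_i$ or over a double cover of $\Delta_i$. Therefore $\hh(Y)$ is a sum of classes of Prym varieties of double covers of smooth curves. If the base has genus $\gamma$ and there are $2s$ branch points, the Prym variety has dimension $d=\gamma-1+s$. If $d>0$ the cover depends on $3\gamma-3+2s\leq 3d$ parameters.\end{proof}

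\section{Terminal Fano threefolds and their Du Val sections}
In this section $Y$ is a Fano threefold with terminal singularities, $K:=K_Y$ and $Y^0$ is the smooth locus. We fix an algebraically closed field of definition $\mathbf k$ of transcendence degree $t(Y)$, and make all choices over $\mathbf k$. Let $H$ be very ample and let $S$ be a general member of $|L|$, where
\begin{equation}
L:=-K+aH,\qquad a\gg0.
\end{equation}
Then $S$ is smooth in $Y^0$ and misses the Gorenstein singular points. At a point $p$ of index $r\geq2$ it is a general anticanonical divisor of the germ $(Y,p)$. Let $S^\sharp$ be its preimage in the index one cover $Y^\sharp$. By Reid \cite[(6.4), (10.3)]{Re} both $S$ and $S^\sharp$ are Du Val, and
\begin{equation}\label{RR}
h^0(-K)=\chi(\cO_Y(-K))=\tfrac12(-K)^3+3-\sum_pc_p,
\end{equation}
with the following possibilities. Here $A_0$ is a smooth point, and $k\geq2$ in the fourth case.
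\begin{equation}\label{table}
\begin{array}{c|cccccc}
\text{type}&cA/r&cAx/4&cAx/2&cD/2&cD/3&cE/2\\\hline
S^\sharp&A_{k-1}&A_{2k-2}&A_{2k-1}&D_{k+1}&D_4&E_6\\
S&A_{kr-1}&D_{2k+1}&D_{k+2}&D_{2k}&E_6&E_7\\
c_p&\leq kr/8&(2k+1)/8&1/2&k/4&2/3&3/4
\end{array}
\end{equation}
The pair $(Y,S)$ is plt by inversion of adjunction. As $K+S$ is Cartier, it is canonical.

Let $\pi:Z\to Y$ be a resolution obtained by blowing up over the singular points, with reduced exceptional divisor $E=\sum E_i$. We require $D:=E+S'$ to have simple normal crossings, where $S'$ is the strict transform of $S$. The threefold $Z$ is rationally connected. The singularities being isolated and rational, the map $H^3(Z)\to\bigoplus H^3(E_i)$ is onto and $H^i(\cO_E)=0$ for $i>0$, see \cite{St}. So $\hh(Y)=[A(Y)]$ for an isogeny factor $A(Y)$ of $J(Z)$, of dimension
\begin{equation}
g(Y)=h^{2,1}(Z)-\sum q(E_i).
\end{equation}
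The Abel--Jacobi map of $Z$ is surjective \cite{BS} and its image descends to $\mathbf k$ \cite{ACV}. Hence
\begin{equation}\label{tA}
t(A(Y))\leq t(Y).
\end{equation}
To a $\QQ$-Cartier Weil divisor $N$ on $Y$ we associate the vector bundle
\begin{equation}
\cF(N):=\Omega^2_Z(\log E)(\lceil\pi^*N\rceil-E).
\end{equation}

\begin{lemm}\label{F0} $\chi(\cF(0))=\rho(Y)-g(Y)$.\end{lemm}
\begin{proof} Use $0\to\cF(0)\to\Omega^2_Z\to\bigoplus\omega_{E_i}\to0$. We have $\chi(\Omega^2_Z)=\rho(Z)-h^{2,1}(Z)$, and $\chi(\omega_{E_i})=1-q(E_i)$ because $H^2(\cO_E)=0$. The number of the $E_i$ is $\rho(Z)-\rho(Y)$.\end{proof}

\begin{lemm}\label{KS} If $\Aut Y$ is finite then $t(Y)\leq-\chi(\cF(-K))$.\end{lemm}
\begin{proof} The vanishing theorem \cite[Theorem 2.1.1]{AMPW} says that $H^i(\Omega^j_Z(\log E)(\lceil A\rceil-E))=0$ for $i+j>3$, if $A$ is an ample $\QQ$-divisor with fractional part supported on $E$. Take $A=-\pi^*K-\varepsilon E'$, where $E'$ is effective and exceptional and $-E'$ is $\pi$-ample. Then $\cF(-K)$ has no cohomology in degrees $2$ and $3$. It restricts to the tangent bundle on $Y^0$, so it has no sections either. Thus $-\chi(\cF(-K))=h^1(\cF(-K))$.

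Since $K_Z\geq\pi^*K$, we have $T_Z(-\log E)=\Omega^2_Z(\log E)(-K_Z-E)\subset\cF(-K)$. Working over $\mathbf k$, the Kodaira--Spencer map of $Y^0$ therefore factors as
$$
\mathrm{Der}(\mathbf k/\overline\QQ)\to H^1(T_Z(-\log E))\to H^1(\cF(-K))\to H^1(T_{Y^0}).
$$
The first space has dimension $t(Y)$, so it suffices to see that the composition is injective. Let $y$ be the Hilbert point of a pluri-anticanonical embedding of $Y$ over $\mathbf k$, and let $B$ be the closure of $y$ over $\overline\QQ$. By minimality $\mathbf k$ is algebraic over $\overline\QQ(B)$. The action map $\mathrm{PGL}\times B\to\mathrm{Hilb}$ is generically finite. Otherwise the orbit of $y$ would meet $B$ along a curve, hence would meet a hypersurface of $B$ defined over $\overline\QQ$, against minimality. By generic smoothness and homogeneity the action map is unramified at $(1,y)$. Now a derivation with trivial class lifts to $Y^0$, so it acts on the pluri-anticanonical sections. The tangent vector to $B$ which it defines is then tangent to the orbit of $y$, so it is zero.\end{proof}

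It remains to compare $\cF(0)$ and $\cF(-K)$. We first join $\cF(0)$ to $\cF(L)$ by the increasing family
\begin{equation}
\cH_\theta:=\Omega^2_Z(\log D)(\lceil\theta\pi^*S\rceil-D),\qquad0\leq\theta\leq1.
\end{equation}
Restriction of forms to $S'$ gives
\begin{equation}\label{ends}
\cF(0)/\cH_0=\omega_{S'},\qquad\cF(L)/\cH_1=\omega_{S'}(\lceil\pi^*S\rceil).
\end{equation}
For a non Gorenstein point $p$, let $E_{p,\theta}$ be the union of the $E_i$ over $p$ whose coefficient in $\theta\pi^*S$ is an integer. It is empty for all but finitely many $\theta$. Put
$$
\mathcal Q_{p,\theta}:=\Omega^2_Z(\log D)(\lfloor\theta\pi^*S\rfloor)|_{E_{p,\theta}}.
$$
For $0<\theta<1$ we have $\cH_{\theta+\varepsilon}/\cH_\theta=\bigoplus_p\mathcal Q_{p,\theta}$. The quotient $\cH_\varepsilon/\cH_0$ maps onto $\bigoplus_p\mathcal Q_{p,0}$ with kernel $\Omega^2_Z(\log D)(-E)|_{S'}$. By the residue sequence this kernel is an extension of $\Omega^1_{S'}(\log E)(-E)$ by $\omega_{S'}$. Together with \eqref{ends} this yields
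\begin{equation}\label{sum}
\chi(\cF(L))-\chi(\cF(0))=\chi\bigl(\Omega^1_{S'}(\log E)(-E)\bigr)+\chi\bigl(\omega_{S'}(\lceil\pi^*S\rceil)\bigr)+\sum_p\sum_{0\leq\theta<1}\chi(\mathcal Q_{p,\theta}).
\end{equation}

The last terms are controlled by topology. Let $s$ be an equation of $S^\sharp$ in $Y^\sharp$ which is an eigenvector of the Galois group. Its character is faithful, and $\varphi:=s^r$ is an equation of $rS$ on $(Y,p)$. So the Milnor fibre $M$ of $\varphi$ is isomorphic to that of $s$, that is, to the Milnor fibre of the Du Val singularity $S^\sharp$. It is a bouquet of $2$-spheres, and $H_2(M,\ZZ)$ is the root lattice of $S^\sharp$. Let $n_{p,\theta}$ be the multiplicity of $e^{2\pi i\theta/r}$ as an eigenvalue of the monodromy $T$ of $\varphi$ on $H_2(M)$.

\begin{lemm}\label{jump} $\chi(\mathcal Q_{p,\theta})\geq-n_{p,\theta}$ for $0\leq\theta<1$.\end{lemm}
\begin{proof} We work near $\pi^{-1}(p)$. Let $\mathcal W$ be the quotient of $\Omega^1_Z(\log D)$ by the nowhere vanishing section $d\log\varphi$. It has rank two and determinant $\omega_Z(D)$, and $\Omega^2_Z(\log D)$ is an extension of $\wedge^2\mathcal W$ by $\mathcal W$. Put
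$$a_j:=\chi\bigl(\wedge^j\mathcal W\otimes\cO(\lfloor\theta\pi^*S\rfloor)|_{E_{p,\theta}}\bigr),$$
so that $\chi(\mathcal Q_{p,\theta})=a_1+a_2$. Let $E_i^0$ be the complement in $E_i$ of the other components of $D$. The restriction of $\mathcal W$ to $E_i$ is its logarithmic cotangent bundle, whose second Chern number is $e(E_i^0)$. By Riemann--Roch
$$a_0-a_1+a_2=\sum_{E_i\subset E_{p,\theta}}e(E_i^0).$$
If $N_i$ is the order of $\varphi$ along $E_i$, the condition $E_i\subset E_{p,\theta}$ means that $e^{2\pi i\theta/r}$ is an $N_i$-th root of unity. By A'Campo's formula \cite{AC} the monodromy zeta function is $\prod(1-z^{N_i})^{-e(E_i^0)}$. So the sum equals $n_{p,\theta}$ if $\theta>0$, and $n_{p,0}+1$ if $\theta=0$. Since
$$a_1+a_2=a_0+2a_2-(a_0-a_1+a_2),$$
it suffices to prove that $a_2\geq0$ and $a_0\geq0$, and that $a_0=1$ if $\theta=0$. The last assertion follows from $H^i(\cO_E)=0$ for $i>0$.

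The sheaves $\omega_c:=\omega_Z(\lceil c\pi^*S\rceil)$, $c\in\QQ$, have no higher direct images, by Kawamata--Viehweg vanishing. Neither has $\omega_Z(S')$, by Grauert--Riemenschneider vanishing on $Z$ and $S'$. The sheaf which defines $a_2$ is $\omega_{\theta+\varepsilon}/\omega_\theta$ if $\theta>0$, and $\omega_\varepsilon/\omega_Z(S')$ if $\theta=0$. For $\theta>0$, the sheaf which defines $a_0$ is Serre dual on $E_{p,\theta}$ to $\omega_{\varepsilon-\theta}/\omega_{-\theta}$. These quotients have no higher cohomology, so $a_2$ and $a_0$ are non negative.\end{proof}

Let $\mu_p$ be the Milnor number of $(S,p)$ and put
\begin{equation}
\nu_p:=\mu_p-\sum_{0\leq\theta<1}n_{p,\theta}.
\end{equation}

\begin{lemm}\label{local} $\nu_p\geq c_p$.\end{lemm}
\begin{proof} The sum is at most the Milnor number of $S^\sharp$. For the types $cA/r$, $cD/2$, $cD/3$, $cE/2$ this gives $\nu_p\geq k(r-1)$, $k-1$, $2$, $1$ respectively, which suffices by \eqref{table}.

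In the two remaining cases $S=\CC^2/\Gamma$ and $S^\sharp=\CC^2/\Gamma'$, with $\Gamma$ binary dihedral and $\Gamma'$ cyclic of order $n=2k-1$ or $2k$. We claim that the sum is at most $\lfloor n/2\rfloor$. This is clear for $n\leq2$. For $n\geq3$ the isometry $T$ of $A_{n-1}$ is $\pm w$ with $w\in\mathfrak S_n$, and the sign is its action on the discriminant group $H_1(\partial M,\ZZ)=\Gamma'$. Geometrically, $T$ rotates the value of $s$ through $2\pi/r$ and returns by a generator of $\Gamma/\Gamma'$. The boundaries of the fibres of $s$ form a trivial family over the whole disc. So $T$ acts on $\Gamma'$ as that generator does, by inversion, and $T=-w$. An $\ell$-cycle of $w$ contributes to $-w$, acting on $\CC^n$, exactly $\lfloor\ell/2\rfloor$ eigenvalues with argument in $[0,\pi)$. This proves the claim. Hence $\nu_p\geq k+2$ for $cAx/4$ and $\nu_p\geq2$ for $cAx/2$.\end{proof}

\begin{prop}\label{compare} $\chi(\cF(-K))-\chi(\cF(0))\geq\frac12(-K)^3-18$.\end{prop}
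\begin{proof} We evaluate the first two terms on the right of \eqref{sum}. The sheaf $\Omega^1_{S'}(\log E)(-E)$ is the kernel of the surjection $\Omega^1_{S'}\to\bigoplus\omega_{C_i}$, where the $C_i\cong\PP^1$ are the exceptional curves of $S'\to S$. Noether's formula reads $\chi(\Omega^1_{S'})=K_{S'}^2-10\chi(\cO_{S'})$. As $S$ is Du Val, the first term is $K_S^2-10\chi(\cO_S)+\sum\mu_p$.

For the second term use
$$0\to\omega_Z(\lceil\pi^*S\rceil)\to\omega_Z(S'+\lceil\pi^*S\rceil)\to\omega_{S'}(\lceil\pi^*S\rceil)\to0.$$
By Kawamata--Viehweg vanishing on $Z$ and $S'$ these sheaves have no higher direct images. As $(Y,S)$ is canonical, the first two push forward to $\cO_Y(K+L)$ and $\cO_Y(K+2L)$. Write $\chi(N)$ for $\chi(\cO_Y(N))$ and put
\begin{align*}
\Phi(N)&:=\chi(\cF(N))-\chi(\cF(0)),\\
\Psi(N)&:=(K+N)^2N-10\bigl(\chi(0)-\chi(-N)\bigr)+\chi(K+2N)-\chi(K+N).
\end{align*}
Then \eqref{sum} and lemma \ref{jump} give $\Phi(L)-\Psi(L)\geq\sum\nu_p$.

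The function $\Phi-\Psi$ does not change when $H$ is added to $N$. Indeed, on a smooth threefold Riemann--Roch gives the same polynomial
$$\tfrac12N^3+\tfrac14N^2K+\tfrac14NK^2-\tfrac34Nc_2$$
for both $\Phi$ and $\Psi$. On $Y$ the increment of each term is computed on a smooth member of $|H|$ contained in $Y^0$, so it is given by the same formula as in the smooth case. Therefore $\Phi(-K)\geq\Psi(-K)+\sum\nu_p$. Finally $\Psi(-K)=h^0(-K)-21$, because $\chi(0)=1$ and $\chi(K)=-1$. We conclude by \eqref{RR} and lemma \ref{local}.\end{proof}

The left hand side in proposition \ref{compare} is an integer greater than $-18$. With lemmas \ref{F0} and \ref{KS} this proves theorem \ref{fano}.

\section{Covers with group $W(E_8)$ and Del Pezzo fibrations}
Let $\Lambda$ be the positive definite lattice $E_8$, let $W$ be its Weyl group and $\mathfrak h:=\Lambda\otimes\CC$. Fix roots $r_1,\dots,r_n$ which span $\Lambda_\QQ$. In $\PP^1$ take $n$ disjoint discs $D_j$, with two points in each. Let
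\begin{equation}
\psi:C\to\PP^1
\end{equation}
be the $W$-cover, possibly disconnected, which is trivial outside the discs and whose monodromy at both points of $D_j$ is the reflection $s_j$ in $r_j$. Let $\LL$ be the associated local system with stalk $\Lambda_\QQ$. By \eqref{dimP} the dimension of $P(\LL)$ is $g=n-8$.

To pass from $C$ to a threefold we use the semiuniversal deformation of the singularity $E_8$:
\begin{equation}\label{versal}
y^2=x^3+u^5+(p_2u^3+p_8u^2+p_{14}u+p_{20})x+p_{12}u^3+p_{18}u^2+p_{24}u+p_{30}.
\end{equation}
It is homogeneous if $u,x,y,p_d$ have weights $6,10,15,d$. By Brieskorn's theorem \cite{Br,Sl} the $p_d$ can be identified with basic invariants of $W$ on $\mathfrak h$, with the following properties. The fibre over the image of $z\in\mathfrak h$ has Du Val singularities, whose type is the system of roots vanishing at $z$. Outside the discriminant, the second homology of the fibres is the local system associated to the cover $\mathfrak h\to\mathfrak h/W$. The closure of any fibre in $\PP(1,1,2,3)$ is a Du Val Del Pezzo surface of degree one, smooth along the cuspidal anticanonical curve added at infinity.

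\begin{prop}\label{realize} There is a smooth projective threefold $X$, fibred over $\PP^1$ in Del Pezzo surfaces of degree one, such that $J(X)$ is isogenous to $P(\LL)$.\end{prop}
\begin{proof} Consider the vector bundle $\mathcal V:=(\psi_*\cO_C\otimes\mathfrak h)^W$ of equivariant maps to $\mathfrak h$. At an unramified point of $C$, evaluation maps its fibre onto $\mathfrak h$. At a ramification point it maps the fibre onto a reflection hyperplane. Let $\sigma$ be a general section of a globally generated twist $\mathcal V(N)$. By a dimension count its general value lies on no reflection hyperplane, and no value lies on two.

Substitute $p_d(\sigma)\in H^0(\cO_{\PP^1}(dN))$ in \eqref{versal}. By homogeneity this defines a projective threefold $Y\to\PP^1$ in a $\PP(1,1,2,3)$-bundle, whose local system in the sense of proposition \ref{dP} is $\LL$. Every fibre is a rational surface with at most one node. So the singular points of $Y$ have the form $z_1z_2=z_3^2+z_4^k$. They are resolved by blowing up points, with rational exceptional divisors. The resolution $X$ is rationally connected, since its general fibre is and since it has a section. By proposition \ref{dP} we have $\hh(X)=\hh(Y)=[P(\LL)]$.\end{proof}

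Now we let the $2n$ branch points move. Consider the $g$-dimensional space of relations
\begin{equation}
R:=\Bigl\{c\in\QQ^n\ \Big|\ \sum c_jr_j=0\Bigr\}
\end{equation}
and, for $I\subset\{1,\dots,n\}$, the quadratic form on $R$
\begin{equation}
Q_I(c):=\Bigl|\sum_{j\in I}c_jr_j\Bigr|^2.
\end{equation}

\begin{defi}\it A set $\mathcal N$ of subsets of $\{1,\dots,n\}$ is nested if any two of its members are disjoint or comparable. Its rank is the dimension of the span of the $Q_I$, $I\in\mathcal N$.\end{defi}

\begin{prop}\label{rank} The number of moduli of $P(\LL)$ is at least the rank of any nested set.\end{prop}
\begin{proof} We can assume that the $Q_I$, $I\in\mathcal N$, are independent. Let $\Sigma$ be the complement of the discs, identified with the sheet of $C$ indexed by $1\in W$. There are disjoint simple closed curves $\gamma_I\subset\Sigma$ such that $\gamma_I$ encloses exactly the discs $D_j$ with $j\in I$.

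View $\alpha\in H^1(P(\LL),\QQ)$ as an equivariant map $H_1(C,\QQ)\to\Lambda_\QQ$. The circles $\partial D_j$ and $s_j\partial D_j$ together bound an annulus, so $\alpha(\partial D_j)=c_jr_j$ for some $c_j$. The $\partial D_j$ together bound $\Sigma$, so $c\in R$. All the relations among the translates of the $\partial D_j$ are generated by the translates of these. Hence every $c\in R$ occurs: extend the corresponding map to $H_1(C,\QQ)$ and average over $W$.

The cover is trivial along $\gamma_I$, so the Dehn twist about $\gamma_I$ lifts to the product of the twists about its $|W|$ translates. By the Picard--Lefschetz formula it acts unipotently, and its monodromy form is a non zero multiple of $|\alpha(\gamma_I)|^2=Q_I(c)$. Pinch all the $\gamma_I$ and let $z_I$ be the parameters which smooth the nodes of the resulting pointed rational curve. By the nilpotent orbit theorem the period matrix of $P(\LL)$ is
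$$\sum_I\lambda_I\log(z_I)\,Q_I+(\text{holomorphic}),\qquad\lambda_I\neq0.$$
Its derivatives by $z_I\partial/\partial z_I$ tend to $\lambda_IQ_I$, so they are independent near the boundary.\end{proof}

\section{An array of fifteen roots and the value of $m(g)$}
Let $e_i,f_i$, $0\leq i\leq4$, be vectors with $\sum e_i=\sum f_i=0$ and
$$(e_i,e_j)=(f_i,f_j)=\delta_{ij}-\tfrac15,\qquad(e_i,f_j)=0.$$
The vectors $e_i-e_j$, $f_i-f_j$ and $e_0+e_1+f_0$ generate an even lattice which contains $A_4\oplus A_4$ with index $5$. This is our model of $\Lambda$. We define roots $u_b,v_b,w_b$ by the array
\begin{equation}
\begin{array}{r|ccccc}
b&0&1&2&3&4\\\hline
u_b&e_0-e_1&e_1-e_2&e_2-e_3&e_3-e_4&e_4-e_0\\
v_b&e_1+e_2+f_0&e_2+e_4+f_1&e_3+e_0+f_2&e_4+e_1+f_3&e_0+e_3+f_4\\
-w_b&e_0+e_2+f_0&e_1+e_4+f_1&e_2+e_0+f_2&e_3+e_1+f_3&e_4+e_3+f_4
\end{array}
\end{equation}
They span $\Lambda_\QQ$, each row has sum zero and $u_b+v_b+w_b=0$. So $R$ has dimension $7$, and it consists of the arrays with entries $x_a+y_b$, where $a\in\{u,v,w\}$ indexes the row and $b$ the column.

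\begin{lemm}\label{27} These fifteen roots admit a nested set of rank $27$.\end{lemm}
\begin{proof} Let $\overline Q_I$ be half the part of $Q_I$ made of the monomials $x_ax_{a'}$ and $y_by_{b'}$ with $a\neq a'$, $b\neq b'$. The $15$ singletons give the independent forms $2(x_a+y_b)^2$, and for them $\overline Q_I=0$. We add $12$ subsets whose $\overline Q_I$ are independent. The product of two distinct roots of the row $v$, or of the row $w$, is the number of their common $e_i$ minus one. This gives
$$
\begin{array}{c|cccccc}
I&\{u_0,u_1\}&\{u_3,u_4\}&\{v_1,v_4\}&\{v_2,v_3\}&\{w_0,w_3\}&\{w_1,w_2\}\\\hline
-\overline Q_I&y_0y_1&y_3y_4&y_1y_4&y_2y_3&y_0y_3&y_1y_2
\end{array}
$$
Next take $I_u:=\{u_0,u_1,u_3,u_4\}$, $I_v:=\{v_1,v_2,v_3,v_4\}$ and $I_w:=\{w_0,w_1,w_2,w_3\}$. Modulo the six monomials above, their forms $\overline Q_I$ are $-y_0y_4$, $y_2y_4$ and $y_0y_2$. Finally take the disjoint sets
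$$I_u\cup\{v_0\},\qquad I_v\cup\{w_4\},\qquad I_w\cup\{u_2\}.$$
Modulo monomials in $y$, their forms are $-(u_2,v_0)x_ux_v$, $-(v_0,w_4)x_vx_w$ and $-(w_4,u_2)x_wx_u$, and the three products of roots are equal to $1$.\end{proof}

\begin{proof}[Proof of theorem \ref{E8}] By propositions \ref{dP}, \ref{realize} and \ref{rank} we only need $g+8$ spanning roots with a nested set of the stated rank. The lemma is the case $g=7$.

To pass from $g\geq7$ to $g+1$, choose $j$ with $c_j\neq0$ on $R$ and add the root $r_{n+1}:=r_j$. Add $n+1$ to every member of $\mathcal N$ which contains $j$, then adjoin $\{j\}$ and $\{n+1\}$. The new space of relations is $R\oplus\QQ$, the two copies of $r_j$ having coefficients $c_j-z$ and $z$. The old forms are unchanged, and $2(c_j-z)^2$ and $2z^2$ raise the rank by two.

For $g=6$, note that the $27$ forms are annihilated by a tensor $\xi\in\Sym^2R$ which is unique up to scale. Choose $j$ such that $\xi\notin\Sym^2(\ker c_j)$ and delete $r_j$. The new space of relations is $\ker c_j$, and the restricted forms $Q_{I\smallsetminus\{j\}}$ span all the quadratic forms on it. This property persists if we go on deleting roots with $c_j\neq0$, which settles $g\leq 5$.\end{proof}

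\begin{proof}[Proof of theorem \ref{main}] {\it Lower bounds.} Suppose that every member of a family of abelian varieties with $d$ moduli is isogenous to some $J(X)$. Smooth projective threefolds form countably many families, and isogenies are given by countably many rational matrices. Hence $m(g)\geq d$. So theorem \ref{E8} gives the bounds $g(g+1)/2$ for $g\leq6$ and $2g+13$ for $g\geq7$.

Now let $X$ be one of the threefolds with $g=7$. It contains a rational surface, hence a birational model of any given smooth curve $B$. Resolve this model by blowing up points of $X$, then blow it up. The intermediate Jacobian becomes $J(X)\times J(B)$. For $g\geq9$ these products have $27+3(g-7)-3=3g+3$ moduli.

{\it Upper bounds.} A $d$-dimensional subvariety of $\mathcal A_g$ contains points with $t\geq d$, so it suffices to prove
\begin{equation}\label{upper}
t(J(X))\leq\max\{2g+13,\,3g+3\}.
\end{equation}
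Run a minimal model program from $X$ to a Mori fibre space $Y$. It extracts no divisor and the divisors it contracts are uniruled. So $\hh(X)-\hh(Y)$ is a sum of classes of Jacobians. If the base of $Y$ is a surface, proposition \ref{conic} gives $t(J(X))\leq3g$. If $Y$ is Fano and $\Aut Y$ is infinite, then $Y$ is birationally ruled and hence rational. In this case $J(X)$ is a product of Jacobians \cite{CG}, and again $t(J(X))\leq3g$.

In the remaining cases $J(X)$ is isogenous to $A\times J$, where $J$ is a product of Jacobians and $A$ is $P(\LL)$ or $A(Y)$. For a Del Pezzo fibration this follows from proposition \ref{dP}, since the fibres are uniruled. Let $d:=\dim A$. In the Fano case $t(A)\leq d+16$, by \eqref{tA} and theorem \ref{fano}. So in both cases
$$t(A)\leq\min\{d(d+1)/2,\,2d+13\}\leq3d+6.$$
If $g-d\leq1$ then $t(J)\leq g-d$ and $t(J(X))\leq2g+13$. Otherwise $t(J)\leq3(g-d)-3$ and $t(J(X))\leq3g+3$. This proves \eqref{upper}.

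Period maps are algebraic, so for $g\leq6$ one of them contains a Zariski open set of $\mathcal A_g$ in its image. For $g\geq7$ a very general polarized abelian variety has $t=g(g+1)/2$, which exceeds the bound \eqref{upper}.\end{proof}

\section{Tangential involutions of the threefold of degree $10$}
A general prime Fano threefold of degree $10$ is an intersection
\begin{equation}
X=\Gr(2,V_5)\cap\PP^7\cap Q\subset\PP(\wedge^2V_5),
\end{equation}
where $Q$ is a quadric. It has $h^{1,2}=10$, it depends on $22$ moduli and $\Aut X$ is trivial \cite{DIM}. From now on $(X,p)$ is a very general pointed threefold, by which we mean that $t(X,p)=25$.

Let $U_p\subset V_5$ be the subspace corresponding to $p$. The projection from the tangent space to the Grassmannian at $p$ is the map
\begin{equation}
X\dashrightarrow\PP^2,\qquad U\mapsto V_4:=U+U_p.
\end{equation}
Its general fibre $X\cap\Gr(2,V_4)$ is a smooth elliptic quartic through $p$. The tangent space cuts on the Grassmannian the cone over $\PP^1\times\PP^2$ with vertex $p$. So the base scheme $\Gamma$ of the projection is the section of the cone over a twisted cubic by a general quadric through the vertex. It is an irreducible rational sextic, smooth except at $p$, where its ideal is $(xy,yz,zx)$ in analytic coordinates.

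Let $\widetilde X$ be obtained by blowing up $p$ and then the strict transform of $\Gamma$, with exceptional divisors $E$ and $G$. Let $H$ be the hyperplane class. The projection becomes a morphism $\widetilde X\to\PP^2$, given by $H-2E-G=-K_{\widetilde X}$, and it maps $E$ birationally onto $\PP^2$ by a quadratic Cremona map.

\begin{defi}\it The tangential involution $\iota_p$ is the inversion of the generic fibre of $\widetilde X\to\PP^2$ with respect to the origin $E$.\end{defi}

Let $Y\to X$ be the blowing up of the symbolic powers of the ideal of $\Gamma$. Near $p$ it is the toric morphism which joins the midpoints of the sides of a triangle. So it is an extremal divisorial contraction, and the only singular point of $Y$ has type $\frac12(1,1,1)$. One passes from $\widetilde X$ to $Y$ by flopping three lines of $E$ and contracting $E$ to this point. In particular
\begin{equation}\label{half}
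(-K_Y)^3=(-K_{\widetilde X})^3+\tfrac12=\tfrac12.
\end{equation}
The base locus of $|-K_Y|$ lies over $p$, where $-K_Y$ is relatively ample. So $-K_Y$ is nef and big. We denote by $Y_p$ the anticanonical model of $Y$.

\begin{lemm}\label{link} $Y\to Y_p$ is small, and $\iota_p$ is a Sarkisov link $X\leftarrow Y\dashrightarrow Y\to X$.\end{lemm}
\begin{proof} As $\widetilde X$ is a relative minimal model over $\PP^2$, the involution is an isomorphism in codimension one on $\widetilde X$. It preserves $E$, so the same is true on $Y$. It acts on the plane $\Cl Y\otimes\QQ$ and fixes $K_Y$. It does not fix $H$, since $\Aut X$ is trivial. So $-K_Y$ is a positive multiple of $H+\iota_p^*H$ and lies in the interior of the movable cone. The edges of this cone are $H$ and $\iota_p^*H$, and the statement follows.\end{proof}

We recall from \cite[Definition 3.1 and Theorem 4.28]{BLZ} the presentation of the groupoid of birational maps between the Mori fibre spaces birational to $X$. It is generated by isomorphisms and Sarkisov links, which correspond to rank two fibrations. The relations are generated by the trivial ones, which invert a link or compose it with isomorphisms, and by one relation for each rank three fibration, among the links which it dominates. A link over a point can only be dominated by a fibration over a point. The latter is a Mori dream threefold $T$ of Picard rank three, with $-K_T$ big, such that $T$ and the outputs of all its $D$-minimal model programs are terminal and $\QQ$-factorial. It dominates $\iota_p$ if there is a birational contraction $T\dashrightarrow Y$.

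\begin{prop}\label{norel} No rank three fibration dominates $\iota_p$.\end{prop}
\begin{proof} Suppose that $T$ does. A facet of its movable cone which contains a big class defines a divisorial contraction between terminal threefolds, and such a contraction is $K$-negative. So $-K_T$ lies in the interior of the movable cone. Its anticanonical model $\overline T$ is then a terminal Fano threefold with $\rho(\overline T)=3$.

The identity component of $\Aut\overline T$ acts on all the Mori models of $T$, in particular on $X$. Hence $\Aut\overline T$ is finite. The contraction $Y\to X$ is defined over any algebraically closed field of definition of $\overline T$, and it determines $p$ as the singular point of $\Gamma$. Hence $t(\overline T)\geq25$.

Let $F$ be the divisor contracted by $T\dashrightarrow Y$. As $G$ is rational, additivity of $\hh$ gives $g(\overline T)=10+q(F)$. By lemma \ref{link} every small $\QQ$-factorial modification of $Y$ is isomorphic to $Y$. So, after a small modification of $T$, we can assume that $F$ is the exceptional divisor of an extremal contraction $T\to Y$. If its centre is a smooth point, or contains the singular point, the contraction is a weighted blowing up of that point \cite{Kaw,Ka2} and $F$ is rational. Otherwise the centre is a curve $B$ in the smooth locus. As $-K_T$ is movable, for some $n$ there is a system in $|-nK_Y|$ with no fixed divisor and with multiplicity at least $n$ along $B$. Intersecting two members with the nef class $-K_Y$, we get $-K_Y\cdot B\leq\frac12$ from \eqref{half}. This number is an integer, so $B$ is a flopping curve. Then $B$ is rational and so is $F$.

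Thus $g(\overline T)=10$, and theorem \ref{fano} gives $25\leq10+17-3$, a contradiction.\end{proof}

\begin{proof}[Proof of theorem \ref{khashin}] The threefold $Y_p$ determines $(X,p)$ and $\Aut X$ is trivial, so the $Y_p$ are pairwise non isomorphic. Send to the generator of index $p$ each link whose rank two fibration lies over a point and has anticanonical model isomorphic to $Y_p$. Send all other links and all isomorphisms to the identity. The trivial relations are respected, and the others are respected by proposition \ref{norel}. This defines a homomorphism on the groupoid, which we restrict to $\Bir X$. A link with anticanonical model $Y_p$ is centred at a sextic curve on both sides, so it is of none of Khashin's five types.\end{proof}

\medskip\par\underline{\it Concluding remarks}\par
For $g=7$, theorem \ref{main} shows that intermediate Jacobians fill a hypersurface of $\mathcal A_7$, as Jacobians do in $\mathcal A_4$. We do not know a modular form which vanishes on it. Theorem \ref{khashin} refutes the proposed list of generators of $\Bir X$, but it does not provide a complete one. Theorem \ref{fano} applies to the anticanonical model of every link over a point in the birational class of $X$, and it may be of use for that classification.

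\begin{thebibliography}{ADFIO}
\bibitem[AC]{AC} N. A'Campo, {\it La fonction z\^eta d'une monodromie}, Comment. Math. Helv. 50 (1975).
\bibitem[ACV]{ACV} J. Achter, S. Casalaina-Martin, C. Vial, {\it Distinguished models of intermediate Jacobians}, J. Inst. Math. Jussieu 19 (2020).
\bibitem[ADFIO]{ADFIO} V. Alexeev, R. Donagi, G. Farkas, E. Izadi, A. Ortega, {\it The uniformization of the moduli space of principally polarized abelian $6$-folds}, J. Reine Angew. Math. 761 (2020).
\bibitem[AMPW]{AMPW} D. Arapura, K. Matsuki, D. Patel, J. W{\l}odarczyk, {\it A Kawamata--Viehweg type formulation of the logarithmic Akizuki--Nakano vanishing theorem}, Math. Z. 303 (2023), arXiv:1806.01137.
\bibitem[Be]{Be} A. Beauville, {\it Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ec. Norm. Sup. 10 (1977).
\bibitem[BLZ]{BLZ} J. Blanc, S. Lamy, S. Zimmermann, {\it Quotients of higher-dimensional Cremona groups}, Acta Math. 226 (2021).
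\bibitem[BS]{BS} S. Bloch, V. Srinivas, {\it Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem[Br]{Br} E. Brieskorn, {\it Singular elements of semi-simple algebraic groups}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), vol. 2.
\bibitem[BF]{BF} G. Brown, E. Fatighenti, {\it Hodge numbers and deformations of Fano $3$-folds}, arXiv:1707.00653.
\bibitem[CG]{CG} C. H. Clemens, P. Griffiths, {\it The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).
\bibitem[CPR]{CPR} A. Corti, A. Pukhlikov, M. Reid, {\it Fano $3$-fold hypersurfaces}, in Explicit birational geometry of $3$-folds, Cambridge, 2000.
\bibitem[DIM]{DIM} O. Debarre, A. Iliev, L. Manivel, {\it On the period map for prime Fano threefolds of degree $10$}, J. Algebraic Geom. 21 (2012).
\bibitem[Kan]{Kan} V. Kanev, {\it Intermediate Jacobians and Chow groups of threefolds with a pencil of del Pezzo surfaces}, Ann. Mat. Pura Appl. 154 (1989).
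\bibitem[Kaw]{Kaw} M. Kawakita, {\it Divisorial contractions in dimension three which contract divisors to smooth points}, Invent. Math. 145 (2001).
\bibitem[Ka1]{Ka1} Y. Kawamata, {\it Boundedness of $\QQ$-Fano threefolds}, Contemp. Math. 131 (1992).
\bibitem[Ka2]{Ka2} Y. Kawamata, {\it Divisorial contractions to $3$-dimensional terminal quotient singularities}, in Higher-dimensional complex varieties (Trento, 1994), de Gruyter, 1996.
\bibitem[Na]{Na} Y. Namikawa, {\it Smoothing Fano $3$-folds}, J. Algebraic Geom. 6 (1997).
\bibitem[Re]{Re} M. Reid, {\it Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem[Sa]{Sa} T. Sano, {\it On deformations of $\QQ$-Fano $3$-folds}, J. Algebraic Geom. 25 (2016).
\bibitem[Sl]{Sl} P. Slodowy, {\it Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815, Springer, 1980.
\bibitem[St]{St} J. Steenbrink, {\it Mixed Hodge structures associated with isolated singularities}, Proc. Sympos. Pure Math. 40 (1983).
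\bibitem[Zi]{Zi} S. Zikas, {\it Rigid birational involutions of $\PP^3$ and cubic threefolds}, J. \'Ec. polytech. Math. 10 (2023).
\end{thebibliography}
\end{document}
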